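\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Ex}{\mathbb E}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\ket}[1]{|#1\rangle}

\title[An $\widetilde O(n)$-Time Quantum Sampler for Ferromagnetic Ising Models]{An $\widetilde O(n)$-Time Quantum Sampler for Ferromagnetic Ising Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a quantum algorithm that approximately samples from a ferromagnetic Ising model with $n$ vertices and $m$ edges in time $\tO(\sqrt{mn}+n)$, for arbitrary interactions and arbitrary consistent fields, including zero field.
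This is optimal up to polylogarithmic factors.
On simple graphs at a fixed temperature the time is $\tO(n)$.
In that setting the classical sampler of Feng, Guo and Zhang takes time $\tO(n^2)$, and every classical sampler needs $\Omega(n^2)$ queries in the worst case.
The algorithm combines graph contraction with quantum annealing of the even-subgraph model.
The cost of the annealing is governed by a covariance inequality for the number of odd-degree vertices.
\end{abstract}

\maketitle

\section{Introduction}

The ferromagnetic Ising model is one of the few spin systems that can be sampled in polynomial time on every graph and at every temperature.
This paper asks how small the polynomial can be, and answers the question for quantum algorithms.

Let $G=(V,E)$ be a loopless multigraph with $n\geq2$ vertices and $m$ edges.
Each edge $e$ has an interaction $\beta_e\geq1$, and each vertex $v$ has a field $\lambda_v\geq1$.
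The \emph{Gibbs distribution} is
\[
  \forall\sigma\in\{0,1\}^V,\quad
  \mu(\sigma)\propto\prod_{e=uv\in E:\ \sigma_u=\sigma_v}\beta_e\prod_{v\in V:\ \sigma_v=1}\lambda_v .
\]
The model has \emph{zero field} if $\lambda_v=1$ for all $v$.
The task is to output a configuration whose law is within total variation distance $\eps$ of $\mu$.
We write $\TV$ for this distance, and $\tO$ hides factors polylogarithmic in $(m+n)/\eps$.

A polynomial-time sampler follows from the work of Jerrum and Sinclair \cite{JS93} and of Randall and Wilson \cite{RW99}.
Guo and Jerrum \cite{GJ18} obtained another from the random-cluster dynamics.
Near-linear time is known when the fields are bounded away from one \cite{CZ23}, and at zero field up to and including the tree uniqueness threshold \cite{Mia26}.
For arbitrary graphs at zero field, the fastest sampler in the literature is due to Feng, Guo and Zhang \cite{FGZ26}.
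When all interactions equal a constant $\beta>1$, it takes time $\tO(m)+\tO_\beta(n^2)$, which is $\tO_\beta(n^2)$ on simple graphs.
The first term is the cost of sparsifying the input.
The second comes from the random-cluster dynamics, which they conjecture does not mix in near-linear time.
We show that a quantum computer reduces both terms as far as possible.

The input is given by adjacency arrays, which may be queried in superposition.
One can ask for the degree and the field of a vertex, or for the content of a \emph{port} $(v,i)$.
The latter is the triple $(u,j,\beta_e)$, where $e=uv$ is the $i$th edge at $v$ and the $j$th edge at $u$.\footnote{For a simple graph with sorted arrays, $j$ can be found by binary search. The $\tO_\beta(n)$ bound in Theorem~\ref{thm:main} does not use $j$.}
The parameters are rationals with $\tO(1)$ bits.
We use the quantum analogue of a random-access machine, as in \cite{Amb07,BJY24}.
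It has $\tO(m+n)$ qubits of memory, initially zero, and a \emph{random access gate} that swaps a work qubit with the memory qubit named by an address register.
Time counts these gates, one- and two-qubit gates, measurements, queries and classical operations.

\begin{theorem}\label{thm:main}
There is a quantum algorithm that, given $G$, interactions $\beta_e\geq1$, fields $\lambda_v\geq1$ and $\eps\in(0,1/2)$, outputs a configuration whose law is within total variation distance $\eps$ of $\mu$, in time
\[
  \tO\bigl(\sqrt{mn}+n\bigr).
\]
If $G$ is simple and $\beta_e\geq\beta$ for all $e$, where $\beta>1$ is a constant, then time $\tO_\beta(n)$ suffices.
\end{theorem}

The first bound is uniform in the parameters.
It therefore covers weak interactions such as $\beta_e=1+c/n$, which the sparsification of \cite{FGZ26} excludes.
If the input is a plain list of edges, building the arrays first gives total time $\tO(m+n)$.
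The second bound matches the length of the output up to polylogarithmic factors.
The next theorem, proved in Appendix~\ref{sec:lower}, shows that the first bound is also optimal, and that no classical algorithm attains the second.

\begin{theorem}[Lower bounds]\label{thm:lower}
The following hold at zero field.
\begin{enumerate}
  \item For all $k\geq d\geq1$ with $k$ sufficiently large, there is a simple graph with $n=k+d$ vertices and $m=\Theta(nd)$ edges on which sampling to error $1/2$, for unknown interactions $\beta_e\in\{1,n^3\}$, requires $\Omega(\sqrt{mn})$ quantum queries.
  \item For every $\beta>1$ there is $\eps>0$ such that sampling to error $\eps$ on connected simple graphs with all interactions equal to $\beta$ requires $\Omega_\beta(n^2)$ classical queries in the worst case.
\end{enumerate}
\end{theorem}

The same quantum time $\tO(\sqrt{mn})$ is known for minimum spanning trees \cite{DHHM06}, constant-accuracy spectral sparsification \cite{AdW22}, and random spanning trees \cite{AGJL25}.
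Those problems have near-linear classical algorithms.
For the Ising model none is known, and our main difficulty is already present on graphs of bounded degree.

\subsection{Algorithm Overview}

As in \cite{FGZ26}, we first contract sets of vertices that are very likely to be monochromatic, and then sample from the contracted model.
Put $\rho_e:=(\beta_e-1)/(\beta_e+1)$.
For a partition $\cP$ of $V$, let $E_\cP$ be the set of edges between different blocks, and let $\mu_\cP$ be $\mu$ conditioned on every block being monochromatic.
This is the Ising model on the contracted graph.
In intermediate statements, $\tO$ also hides powers of $\log(1/\eta)$.

\begin{theorem}[Ising sparsification]\label{thm:sparse}
For $\eta\in(0,1/2)$, there are an explicit number $B_0=\tO(n)$ and a quantum algorithm running in time $\tO(\sqrt{mn}+n)$ that, with probability at least $1-\eta$, outputs a partition $\cP$ with
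\[
  \TV(\mu_\cP,\mu)\leq\eta\qquad\text{and}\qquad\sum_{e\in E_\cP}\rho_e\leq B_0 .
\]
If $G$ is simple and all $\beta_e\geq\beta>1$, this can be done in time $\tO_\beta(n)$ with $B_0=\tO_\beta(n)$.
In that case $|E_\cP|\leq B_0$, and the algorithm also lists $E_\cP$.
\end{theorem}

Fields are removed in the usual way.
Add a \emph{ghost vertex} and join it to each $v$ by an edge of interaction $\lambda_v$.
To obtain $\mu$, sample from this zero-field model and flip all spins if the ghost has spin $0$.
A zero-field model can be written as
\[
  \mu_\rho(\sigma)\propto\prod_{e=uv}\bigl(1+\rho_e(-1)^{\sigma_u+\sigma_v}\bigr).
\]
In this form we also allow the weight $\rho_e=1$, which forces the two spins to agree.

For $S\subseteq E$, write $\rho^S:=\prod_{e\in S}\rho_e$ and let $\partial S$ be the set of odd-degree vertices of $(V,S)$.
We call these vertices \emph{defects}.
The \emph{even-subgraph distribution} is $\nu_0(S)\propto\rho^S\mathbf 1\{\partial S=\emptyset\}$.
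For $x\in[0,1]^E$, an \emph{$x$-percolation} is a random set that contains each edge $e$ independently with probability $x_e$.
Composing the couplings of Grimmett--Janson and Edwards--Sokal gives the following.

\begin{proposition}[\cite{GJ09,ES88}]\label{prop:coupling}
Let $S\sim\nu_0$ and let $X$ be an independent $\rho$-percolation.
Give each component of $(V,S\cup X)$ an independent uniform spin.
The result has law $\mu_\rho$.
\end{proposition}

The second ingredient prepares $\nu_0$ coherently.
For a distribution $\pi$, write $\ket\pi:=\sum_x\sqrt{\pi(x)}\ket x$.
In the graphs we construct, a port may be \emph{blank}, that is, hold no edge.

\begin{theorem}[Preparing the even-subgraph state]\label{thm:even}
Suppose we are given a loopless multigraph on $n\geq2$ vertices with at most $\Delta\geq1$ ports per vertex, weights $\rho_e\in[0,1]$, a number $B\geq\max\{n,\sum_e\rho_e\}$, and $\eta\in(0,1/2)$.
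There is a quantum algorithm running in time $\tO(B\sqrt\Delta)$ that, with probability at least $1-\eta$, outputs a state within Euclidean distance $\eta$ of $\ket{\nu_0}$, up to a global phase.
\end{theorem}

Following \cite{JS93}, we give each defect a weight $t$ and lower $t$ from $1$ to about $1/n$.
At the start the edges are independent, and at the end the subgraph is even with constant probability.
Standard quantum simulated annealing \cite{SBBK08,WA08} pays the square root of a relaxation time at every stage of its schedule.
On a sparse graph, $\sqrt n$ stages and a relaxation bound of $n^2$ would give $n^{3/2}$.

We replace the relaxation time by a bound for one observable, the number $N$ of defects.
For a chain that moves defects along edges, with Dirichlet form $\cE$, we prove that
\begin{equation}\label{eqn:overview}
  \Cov(f,N)^2\leq160\,n^2\Delta\,\cE(f,f)
\end{equation}
for every function $f$, uniformly in $t$.
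We then show that the \emph{whole} schedule can be traversed in a number of quantum walk steps close to the square root of this constant.
The reason for \eqref{eqn:overview} is that the defects of the symmetric difference of two samples can be paired up inside a forest, by paths of total length less than $n$.
A spectral gap is needed only at the end, for at most two defects, to reduce the error from a constant to $\eta$.

Several ideas here come from earlier work.
The annealing procedure is a transducer in the sense of Belovs, Jeffery and Yolcu \cite{BJY24}.
Transducers for quantum walks are studied in \cite{BJY24,ARZ26}, and Cornelissen, Apers and Gribling \cite{CAG26} compose them along an annealing schedule for volume estimation.
He et al.\ \cite{HJLWZ26} analyse classical annealing through the effective resistance of the change in the target distribution, which is the quantity that \eqref{eqn:overview} bounds.
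Poincar\'e inequalities restricted to particular observables appear in \cite{FGZ26,CVY26}, and our encoding of pairs of subgraphs goes back to \cite{JS93}.

\section{A Sublinear-Time Ising Sparsification}\label{sec:sparse}

This section proves Theorem~\ref{thm:sparse}.
Because we allow the weights $0$ and $1$, we first verify the coupling.

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
If $(V,R)$ has $\kappa(R)$ components, then it has $2^{|R|-n+\kappa(R)}$ even subgraphs.
Hence
\[
  \Pr(S\cup X=R)\propto2^{|R|+\kappa(R)}\rho^R\prod_{e\notin R}(1-\rho_e).
\]
Given $R$, a configuration $\sigma$ has probability $2^{-\kappa(R)}$ if all edges of $R$ are monochromatic, and probability zero otherwise.
Summing over $R$ leaves a factor $1+\rho_e$ for each monochromatic edge and $1-\rho_e$ for each other edge.
\end{proof}

Apply the coupling to $G$ with its ghost vertex.
Vertices joined by the percolation receive equal spins.
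Thus, if $X$ is a $\rho$-percolation on $G$, every fixed partition $\cP$ satisfies
\begin{equation}\label{eqn:domination}
  \begin{aligned}
  \TV(\mu_\cP,\mu)&=\mu(\text{some block is not monochromatic})\\
  &\leq\Pr(\text{some block meets two components of }(V,X)).
  \end{aligned}
\end{equation}

We cannot afford to write down an edge set of size $m$, so we use edge sets implicitly.
Suppose that an array with one qubit per edge is used only as a control in the computational basis.
Measuring the array commutes with all such operations.
We may therefore analyse the algorithm as if the array had been measured at the start.

This also gives access to an $x$-percolation with no preparation cost.
Take a fresh array, and let $\mathsf Y_e$ be the rotation sending $\ket0$ to $\sqrt{1-x_e}\ket0+\sqrt{x_e}\ket1$.
To look up $e$, apply $\mathsf Y_e$ to its qubit, use that qubit as the control of a NOT gate, and apply $\mathsf Y_e^{-1}$.
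After conjugation by $\bigotimes_e\mathsf Y_e$, this is an ordinary lookup in an array whose measurement gives an $x$-percolation.

The next lemma is a small variation on the algorithms of D\"urr, Heiligman, H{\o}yer and Mhalla \cite{DHHM06}.
By a spanning forest we mean a forest with the same components as the graph.

\begin{lemma}\label{lem:forest}
Suppose $G$ has $M$ ports in total and membership in $R\subseteq E$ can be looked up in time $\tO(1)$.
A spanning forest of $(V,R)$ can be found with failure probability at most $\eta$ in time $\tO(\sqrt{Mn}+n)$.
If $G$ is simple, has no blank ports, and the number $r_v$ of edges of $E\setminus R$ at each vertex $v$ is known, then time $\tO(n+\sqrt{n|E\setminus R|})$ suffices.
\end{lemma}

\begin{proof}
Start with the empty forest.
In each round, for each current component $C$, search the ports of its vertices for an edge of $R$ leaving $C$.
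Then add the edges found, skipping any that would close a cycle.
After $\lceil\log_2n\rceil$ rounds the forest is spanning.
The lists of ports can be indexed using prefix sums.
Grover search on a list of length $\ell$ takes time $\tO(\sqrt\ell+1)$ with failure probability $\eta/n^2$ \cite{BBHT98}.
By Cauchy--Schwarz, one round takes time $\tO(\sqrt{Mn}+n)$.

If $G$ is simple, at most $|C|-1+r_v$ ports of $v\in C$ fail the test.
It is therefore enough to search the first $|C|+r_v$ ports of $v$, or all of them if there are fewer.
The list for $C$ then has length at most $|C|^2+\sum_{v\in C}r_v$.
The square roots of these lengths sum to at most $n+\sqrt{2n|E\setminus R|}$.
\end{proof}

For simple graphs we also use the following consequence of Karger's cut-counting bound \cite{Kar99}.
A \emph{$K$-strong component} \cite{BK15} is an inclusion-maximal vertex set that induces a $K$-edge-connected subgraph, where singletons count as $K$-edge-connected.

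\begin{proposition}[{\cite[proof of Theorem~2]{FGZ26}}]\label{prop:strong}
Let $\beta>1$, $\eta\in(0,1)$ and
\[
  K:=\left\lceil\frac{\log(2n^5/\eta)}{\log((\beta+1)/2)}\right\rceil .
\]
The $K$-strong components partition $V$.
If each edge is kept independently with probability $(\beta-1)/(\beta+1)$, then with probability at least $1-\eta$ all of them remain connected.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
\emph{General graphs.}
Let $k:=\lceil\log_2(3n^2/\eta)\rceil$, and let $X_1,\ldots,X_k$ be independent $(\rho/k)$-percolations.
Find their components by Lemma~\ref{lem:forest}, with total failure probability at most $\eta/3$.
Put two vertices in the same block of $\cP$ if they are connected in every $X_i$.
This takes time $\tO(\sqrt{mn}+n)$.

Call a pair of vertices \emph{weak} if a $(\rho/k)$-percolation connects them with probability less than $1/2$.
The probability that some block contains a weak pair is at most $n^22^{-k}\leq\eta/3$.
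A $\rho$-percolation dominates the union of $k$ independent $(\rho/k)$-percolations, so it separates a pair that is not weak with probability at most $2^{-k}$.
If no block contains a weak pair, \eqref{eqn:domination} therefore gives $\TV(\mu_\cP,\mu)\leq n^22^{-k}\leq\eta$.

Next let $W:=k\log(3kn^n/\eta)$.
If a fixed partition has crossing edges of total $\rho$-weight more than $W$, then $X_i$ avoids all of them with probability at most $\exp(-W/k)$.
There are at most $n^n$ partitions.
So, except with probability $\eta/3$, for every $i$ the edges between components of $X_i$ have total weight at most $W$.
Each edge of $E_\cP$ is such an edge for some $i$.
We may thus take $B_0:=kW=\tO(n)$.

\emph{Simple graphs.}
We peel off spanning forests, as in \cite{NI92,BK15}.
Let $K$ be as in Proposition~\ref{prop:strong} and let $k:=\lceil2K\log n\rceil$.
Set $R_1:=E$.
For $j=1,\ldots,k+1$, find a spanning forest $F_j$ of $(V,R_j)$ and set $R_{j+1}:=R_j\setminus F_j$.
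Let $\cP$ consist of the components of $(V,F_{k+1})$.
We keep the removed edges in a sorted list.
Since $|E\setminus R_j|\leq kn$, Lemma~\ref{lem:forest} gives total time $\tO_\beta(n)$ with total failure probability $\eta$.
Moreover, $E_\cP\subseteq F_1\cup\cdots\cup F_k$, so we can list $E_\cP$ and take $B_0:=kn$.

Call an edge \emph{outer} if it joins two different $K$-strong components.
Any $r\geq1$ of these components span at most $K(r-1)$ outer edges.
Indeed, for $r\geq2$ their union has a cut with fewer than $K$ edges, by maximality.
This cut splits no $K$-strong component, and we can apply induction to its two sides.

Suppose that $R_j$ has $m_j$ outer edges.
View them as a multigraph whose vertices are the $K$-strong components, and let $r_1,r_2,\ldots$ be the sizes of its connected components.
Then $m_j\leq K\sum_i(r_i-1)$.
The outer edges of $F_j$ give the same connected components, so there are at least $\sum_i(r_i-1)\geq m_j/K$ of them.
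Consequently, $m_{k+1}\leq m(1-1/K)^k\leq m/n^2<1$.
Every block of $\cP$ thus lies in a $K$-strong component.
Proposition~\ref{prop:strong} and \eqref{eqn:domination} now give $\TV(\mu_\cP,\mu)\leq\eta$.
\end{proof}

\section{Preliminaries for quantum walks}\label{sec:walks}

Let $P$ be a Markov kernel on a finite set $\Omega$, reversible with respect to a distribution $\pi$ of full support.
Its Dirichlet form is
\[
  \cE_P(f,f):=\frac12\sum_{x,y}\pi(x)P(x,y)\bigl(f(x)-f(y)\bigr)^2 .
\]
The matrix $\widehat P(x,y):=\sqrt{\pi(x)/\pi(y)}\,P(x,y)$ is symmetric and fixes $\ket\pi$.
For $f:\Omega\to\mathbb R$, let $f\ket\pi$ be the vector with entries $f(x)\sqrt{\pi(x)}$.
If $z=f\ket\pi$, then $\cE_P(f,f)=\langle z,(\Id-\widehat P)z\rangle$.

\subsection{Walk Operators}

Let $\mathcal H=\mathbb C^\Omega\oplus\mathcal A$, and let $\Pi$ be the projection onto $\mathbb C^\Omega$.
In our application, $\mathbb C^\Omega$ is the subspace in which a small auxiliary register is zero.
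A \emph{walk operator} for $P$ \cite{Sze04} is a unitary
\[
  \mathsf W=(2\Pi-\Id)\mathsf Q,\qquad\text{where}\quad
  \mathsf Q=\mathsf Q^*=\mathsf Q^{-1}\quad\text{and}\quad\Pi\mathsf Q\Pi=\widehat P .
\]
Since $\Pi\mathsf Q\ket\pi=\ket\pi$ is a unit vector, both $\mathsf Q$ and $\mathsf W$ fix $\ket\pi$.
It is standard that a spectral gap allows one to project onto this vector.

\begin{lemma}\label{lem:filter}
Suppose $\Var_\pi f\leq R\,\cE_P(f,f)$ for all $f$, where $R\geq1$, and let $\eta\in(0,1/2)$.
There is a test, using $O(\sqrt R\log(1/\eta))$ controlled applications of $\mathsf W$, whose accepting outcome acts on $\mathbb C^\Omega$ by an operator within norm $\eta$ of $\ket\pi\langle\pi|$.
\end{lemma}

\begin{proof}
We have $(\mathsf W+\mathsf W^{-1})\Pi=2\Pi\mathsf Q\Pi$.
By induction, $\Pi\mathsf W^k\Pi=T_k(\widehat P)$ on $\mathbb C^\Omega$, where $T_k$ is the Chebyshev polynomial with $T_k(\cos\vartheta)=\cos k\vartheta$.
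Let $K$ be the least power of two with $K\geq\sqrt{8R}$.
Prepare a uniform superposition over $0\leq k<K$, apply $\mathsf W^k$, and undo the preparation.
Accept if the control register is zero and the state lies in $\mathbb C^\Omega$.
The accepting operator is $K^{-1}\sum_{k<K}T_k(\widehat P)$, which fixes $\ket\pi$.
On the orthogonal complement of $\ket\pi$, each eigenvalue $\cos\vartheta$ of $\widehat P$ satisfies $1-\cos\vartheta\geq1/R$, and so
\[
  \Bigl|\frac1K\sum_{k<K}\cos k\vartheta\Bigr|\leq\frac{2}{K\sqrt{2-2\cos\vartheta}}\leq\frac{\sqrt{2R}}{K}\leq\frac12 .
\]
Repeat this $\lceil\log_2(1/\eta)\rceil$ times, and accept if every repetition accepts.
\end{proof}

\subsection{Catalysts}

The next lemma does not need a spectral gap.
It says that one step of the walk reflects a vector about $\ket\pi$, provided that a suitable vector $w\in\mathcal A$ is present.
The vector $w$ is returned unchanged, and is called a \emph{catalyst} \cite{BJY24}.

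\begin{lemma}\label{lem:catalyst}
Suppose $\Ex_\pi g=0$ and $\Cov_\pi(f,g)^2\leq R\,\cE_P(f,f)$ for all $f$.
Put $\xi:=g\ket\pi$.
Then there is $w\in\mathcal A$ with $\|w\|^2\leq2R$ and
\[
  \mathsf W\bigl(\ket\pi-\xi+w\bigr)=\ket\pi+\xi+w .
\]
\end{lemma}

\begin{proof}
The hypothesis says that $\langle z,\xi\rangle^2\leq R\langle z,(\Id-\widehat P)z\rangle$ for all $z\in\mathbb R^\Omega$.
Thus $\xi$ is orthogonal to the kernel of $\Id-\widehat P$, and $\xi=(\Id-\widehat P)z$ for some real $z$.
For this $z$ the hypothesis gives $\langle z,\xi\rangle\leq R$.
The vector $y:=(\mathsf Q-\Id)z$ satisfies
\[
  \mathsf Qy=-y,\qquad\Pi y=-\xi,\qquad\|y\|^2=2\langle z,(\Id-\widehat P)z\rangle\leq2R .
\]
Write $y=-\xi+w$ with $w\in\mathcal A$.
Then $\mathsf Wy=-(2\Pi-\Id)y=\xi+w$.
Adding $\mathsf W\ket\pi=\ket\pi$ finishes the proof.
\end{proof}

\section{Quantum annealing of the even-subgraph model}\label{sec:even}

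We first show that a covariance bound for one observable suffices for annealing.
We then define the chain, state three inequalities for it, and deduce Theorem~\ref{thm:even}.
The inequalities are proved in the last two subsections.

\subsection{Annealing from a Covariance Bound}

Let $\pi_\theta(x)\propto\pi_0(x)\exp(\theta g(x))$, for $0\leq\theta\leq\ell$, be distributions of full support on $\Omega$.
Let $P_\theta$ be reversible with respect to $\pi_\theta$, with a walk operator $\mathsf W_\theta$ on a common space $\mathbb C^\Omega\oplus\mathcal A$.
A \emph{walk step} applies $\mathsf W_\theta$ or the identity, as determined by a control register that also specifies $\theta$.
It may also do arithmetic on that register, controlled on $\Pi$.

\begin{lemma}[Annealing]\label{lem:anneal}
Let $\ell,A\geq1$, and suppose that for all $\theta\in[0,\ell]$ and all $f$,
\[
  \Cov_{\pi_\theta}(f,g)^2\leq A^2\,\cE_{P_\theta}(f,f)
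  \qquad\text{and}\qquad
  \Ex_{\pi_\theta}\bigl[(g-\Ex_{\pi_\theta}g)^4\bigr]\leq A^2 .
\]
For every $\eta\in(0,1)$, there is a unitary circuit with $O(A\ell^2/\eta^4)$ walk steps that maps $\ket0\ket{\pi_0}$ to within distance $\eta$ of $\ket0\ket{\pi_\ell}$.
\end{lemma}

The circuit passes a long superposition of clock values through the stages of the schedule.
All clock values share the same catalysts, so omitting the catalysts causes only a small error.

\begin{proof}
Write $\psi(\theta):=\ket{\pi_\theta}$ and $\bar g:=g-\Ex_{\pi_\theta}g$.
Differentiating gives
\[
  \psi'=\tfrac12\bar g\,\psi,\qquad
  \psi''=\bigl(\tfrac14\bar g^2-\tfrac12\Var_{\pi_\theta}g\bigr)\psi,
\]
so $\|\psi''\|\leq A$ by the fourth-moment bound.
Let $L:=\lceil4A\ell^2/\eta^2\rceil$ and $\delta:=\ell/L$, and note that $\delta A\leq1$.
Put $\psi_j:=\psi(j\delta)$ for $0\leq j\leq L$.
Extend this by $\psi_j:=\psi_0$ for $j<0$ and $\psi_j:=\psi_L$ for $j>L$.

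For $1\leq j\leq L$, let $\theta_j:=(j-\frac12)\delta$ and $\xi_j:=\frac\delta2\psi'(\theta_j)$.
Lemma~\ref{lem:catalyst}, applied to the function $\delta\bar g/4$, gives $w_j\in\mathcal A$ with $\|w_j\|^2\leq\delta^2A^2/8\leq1$ and
\[
  \mathsf W_{\theta_j}\bigl(\psi(\theta_j)-\xi_j+w_j\bigr)=\psi(\theta_j)+\xi_j+w_j .
\]
By Taylor's theorem, $\psi(\theta_j)-\xi_j$ and $\psi(\theta_j)+\xi_j$ are within $A\delta^2/8$ of $\psi_{j-1}$ and $\psi_j$, respectively.
Hence
\begin{equation}\label{eqn:stage}
  \bigl\|\mathsf W_{\theta_j}(\psi_{j-1}+w_j)-(\psi_j+w_j)\bigr\|\leq A\delta^2/4 .
\end{equation}

Let $K$ be a power of two in $[32L/\eta^2,64L/\eta^2]$.
Add a clock register holding an integer $j$ modulo a power of two larger than $2K+L$.
Define a unitary $\mathsf U$ by the following two operations.
\begin{itemize}
  \item Increase the clock by one on $\mathbb C^\Omega$, and leave it unchanged on $\mathcal A$.
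  \item If the clock now shows $j\in\{1,\ldots,L\}$, apply $\mathsf W_{\theta_j}$.
\end{itemize}
For $0\leq r\leq K$, consider the unnormalised vector
\[
  \Psi_r:=\sum_{j=r-K+1}^{r+L}\ket j\psi_j+\sum_{j=1}^L\ket jw_j .
\]
If $r<K$, the first sum includes $j=0,\ldots,L-1$.
After the shift, each position $j\in\{1,\ldots,L\}$ therefore holds $\psi_{j-1}+w_j$.
Every other occupied position holds $\psi_{j-1}=\psi_j$.
Errors at different positions are orthogonal, so \eqref{eqn:stage} gives
\[
  \|\mathsf U\Psi_r-\Psi_{r+1}\|\leq\sqrt L\,A\delta^2/4 .
\]

Let $\ket{\mathrm{in}}$ and $\ket{\mathrm{out}}$ be the uniform superpositions of clock values over $\{1-K,\ldots,0\}$ and $\{L+1,\ldots,L+K\}$.
With $\Phi:=\sum_{j=1}^L\ket j(\psi_j+w_j)$, we have
\[
  \Psi_0=\sqrt K\,\ket{\mathrm{in}}\psi_0+\Phi,\qquad
  \Psi_K=\sqrt K\,\ket{\mathrm{out}}\psi_L+\Phi,\qquad\|\Phi\|^2\leq2L .
\]
Summing the $K$ errors and dividing by $\sqrt K$ yields
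\[
  \bigl\|\mathsf U^K\ket{\mathrm{in}}\psi_0-\ket{\mathrm{out}}\psi_L\bigr\|
  \leq2\sqrt{\frac{2L}K}+\sqrt{\frac KL}\cdot\frac{A\ell^2}{4L}
  \leq\frac\eta2+\frac\eta2 .
\]
The circuit prepares $\ket{\mathrm{in}}$, applies $\mathsf U^K$, and undoes the preparation of $\ket{\mathrm{out}}$.
\end{proof}

\subsection{The Defect Chain}

For the rest of this section we work in the setting of Theorem~\ref{thm:even}.
Ports of edges of weight zero are treated as blank, so all $\rho_e>0$.
We pad every array with blank ports to length $\Delta$.
Write $N(S):=|\partial S|$, and for $s,t\in(0,1]$ define
\[
  \forall S\subseteq E,\quad\nu_{s,t}(S)\propto s^{|S|}\,t^{N(S)}\rho^S .
\]
For $Y\subseteq V$, let $\Omega_Y:=\{S:\partial S=Y\}$ and $Z_Y:=\sum_{S\in\Omega_Y}\rho^S$.
Let $\Omega_2$ consist of the subgraphs with exactly two defects, and let $\Omega_{\leq2}:=\Omega_\emptyset\cup\Omega_2$.
We need two standard facts.

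\begin{lemma}\label{lem:ferro}
We have $Z_Y\leq Z_\emptyset$ for every $Y\subseteq V$, and $\nu_{1,t}(v\in\partial S)\leq t$ for every $v\in V$.
\end{lemma}

\begin{proof}
Let $\tau$ be uniform on $\{\pm1\}^V$, and put $h(\tau):=\prod_{e=xy}(1+\rho_e\tau_x\tau_y)\geq0$.
Expanding the product shows that $Z_Y=\Ex[h(\tau)\prod_{y\in Y}\tau_y]\leq\Ex[h(\tau)]=Z_\emptyset$.
Now put $h_v(\tau):=h(\tau)\prod_{x\neq v}(1+t\tau_x)\geq0$.
The same expansion shows that the sum of $t^{N(S)}\rho^S$ is $t\,\Ex[h_v(\tau)\tau_v]$ over sets with $v\in\partial S$, and $\Ex[h_v(\tau)]$ over the other sets.
The ratio is at most $t$.
\end{proof}

For $S\subseteq E$, define a distribution on $V$ by
\[
  p_S(v):=\frac1{2n}+\frac{\mathbf 1\{v\in\partial S\}}{2N(S)}\quad\text{if }N(S)>0,
  \qquad p_S(v):=\frac1n\quad\text{if }N(S)=0 .
\]
A \emph{move} is a triple $(S,v,e)$ in which $v$ is an endpoint of the edge $e$.
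We always write $u$ for the other endpoint and $S':=S\oplus\{e\}$, where $\oplus$ is symmetric difference.
The reverse move is $(S',u,e)$.

Let $\pi$ be a distribution with support $\Omega\subseteq2^E$.
From $S\in\Omega$, the \emph{defect chain} for $\pi$ draws $v\sim p_S$ and a uniform $i\in\{1,\ldots,\Delta\}$.
If the port $(v,i)$ holds an edge $e$, the chain goes to $S'$ with probability
\[
  \alpha(S,v,i):=\min\left\{1,\frac{\pi(S')p_{S'}(u)}{\pi(S)p_S(v)}\right\}.
\]
Otherwise it stays at $S$, and we set $\alpha:=0$ on blank ports.
In stationarity, a move is made with probability
\[
  c(S,v,e):=\frac1\Delta\min\bigl\{\pi(S)p_S(v),\ \pi(S')p_{S'}(u)\bigr\}.
\]
This is the same for a move and its reverse.
The chain is therefore reversible, with Dirichlet form
\begin{equation}\label{eqn:Dirichlet}
  \cE_\pi(f,f)=\frac12\sum_{(S,v,e)}c(S,v,e)\bigl(f(S')-f(S)\bigr)^2 .
\end{equation}
We use it for the distributions $\nu_{s,t}$ and for
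\[
  \pi_*:=\nu_{1,t_*}(\,\cdot\mid\Omega_{\leq2}),\qquad t_*:=\frac1{3n}.
\]
The chain for $\pi_*$ is a version of the worm process \cite{PS01,CGHT16}.

\begin{lemma}\label{lem:implement}
The defect chains for $\nu_{s,t}$ and $\pi_*$ have walk operators that can be applied in time $\tO(1)$, even when $s$ and $t$ are computed from a control register.
\end{lemma}

\begin{proof}
Store $S$ as an array with one bit per edge, addressed by the smaller of the edge's two ports.
Also store a balanced binary tree with leaf set $V$, in which each node holds the number of defects below it.
This representation depends only on $S$, and the tree is all zero when $S$ is even.
Flipping an edge changes $O(\log n)$ counters and can be done reversibly in time $\tO(1)$.

The auxiliary register holds a port and one bit.
Let $\mathsf T$ be a unitary, controlled on $S$, with
\[
  \mathsf T\ket S\ket0=\ket S\sum_{v,i}\sqrt{p_S(v)/\Delta}\,\ket{v,i}
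  \Bigl(\sqrt{1-\alpha(S,v,i)}\,\ket0+\sqrt{\alpha(S,v,i)}\,\ket1\Bigr).
\]
The $p_S$-mass of a subtree is determined by its size, its counter and the root counter.
We can thus prepare $v$ by descending the tree, with one rotation per level.
The number $\alpha$ depends only on $n$, $s$, $t$, $\rho_e$, $N(S)$, the bit of $e$, and the parities of $u$ and $v$.
Hence $\mathsf T$ takes time $\tO(1)$.

Let $\Sigma$ exchange $\ket S\ket{v,i,1}$ with $\ket{S'}\ket{u,j,1}$ whenever $(v,i)$ and $(u,j)$ are the two ports of an edge $e$ and $S,S'\in\Omega$.
It fixes all other basis states.
This involution also takes time $\tO(1)$, since the old port can be erased by querying the new one.

Put $\mathsf Q:=\mathsf T^*\Sigma\mathsf T$.
Its entry between $\ket S\ket0$ and $\ket{S\oplus\{e\}}\ket0$ is
\[
  \sum_{v\in e}\sqrt{\frac{c(S,v,e)}{\pi(S)}\cdot\frac{c(S',u,e)}{\pi(S')}}
  =\frac{\sum_{v\in e}c(S,v,e)}{\sqrt{\pi(S)\pi(S')}}=\widehat P(S,S').
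\]
Its diagonal entry at $\ket S\ket0$ is the probability of staying at $S$, and the remaining entries of $\Pi\mathsf Q\Pi$ vanish.
Thus $(2\Pi-\Id)\mathsf Q$ is a walk operator.
\end{proof}

The following inequality is the core of the analysis.
It allows us to lower $t$.

\begin{lemma}[Defect-count inequality]\label{lem:defect}
Let $t\in(0,1]$ and $\nu:=\nu_{1,t}$.
For every $f:2^E\to\mathbb R$,
\[
  \Cov_\nu(f,N)^2\leq160\,n^2\Delta\,\cE_\nu(f,f).
\]
Moreover, the fourth central moment of $N$ under $\nu$ is at most $12n^2$.
\end{lemma}

Although $\nu_{1,1}$ is a product distribution, preparing it edge by edge is too slow on dense graphs.
We reach it by raising $s$, using the next lemma.

\begin{lemma}\label{lem:edge}
Let $s\in(0,1]$ and $\nu:=\nu_{s,1}$.
For every $f:2^E\to\mathbb R$,
\[
  \Cov_\nu(f(S),|S|)^2\leq Bn\Delta\,\cE_\nu(f,f).
\]
Moreover, the fourth central moment of $|S|$ under $\nu$ is at most $4B^2$.
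\end{lemma}

The last inequality is used for error reduction.

\begin{lemma}\label{lem:worm}
For every $f:\Omega_{\leq2}\to\mathbb R$, we have $\Var_{\pi_*}f\leq72\,n^2\Delta\,\cE_{\pi_*}(f,f)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
We describe one trial.
Fresh memory holds the state $\ket\emptyset$.
Let $s_0:=10^{-4}/B$.
Then $\nu_{s_0,1}(\emptyset)\geq1-10^{-4}$, so $\ket\emptyset$ is within $1/50$ of $\ket{\nu_{s_0,1}}$.

Apply Lemma~\ref{lem:anneal} twice, each time with $A:=13B\sqrt\Delta$ and error $1/50$.
First go from $\nu_{s_0,1}$ to $\nu_{1,1}$, with $g(S)=|S|$ and $\ell=\log(1/s_0)$.
Then go from $\nu_{1,1}$ to $\nu_{1,t_*}$, with $g=-N$ and $\ell=\log(3n)$.
Since $B\geq n$, Lemmas~\ref{lem:edge} and~\ref{lem:defect} supply the hypotheses.
We obtain a state $\phi$ within $3/50$ of $\ket{\nu_{1,t_*}}$, where the latter has all auxiliary registers equal to zero.

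Now perform three tests.
First, test that the auxiliary registers are zero and that $N\leq2$.
Second, apply Lemma~\ref{lem:filter} to the chain for $\pi_*$, with $R=72n^2\Delta$ and error $\eta/3$.
Third, test that $N=0$.
The tests on $N$ read only the root counter.
The trial succeeds if all three tests accept.
The corresponding unnormalised state is within $\eta/3$ of $a\ket{\nu_0}$, where
\[
  a:=\langle\pi_*|\phi\rangle\sqrt{\pi_*(\Omega_\emptyset)} .
\]

By Lemma~\ref{lem:ferro}, the mean of $N$ under $\nu_{1,t_*}$ is at most $1/3$.
As $N$ is even, $\nu_{1,t_*}(\Omega_\emptyset)\geq5/6$.
Hence
\[
  |a|\geq\bigl(\sqrt{5/6}-3/50\bigr)\sqrt{5/6}>3/4 .
\]
The trial thus succeeds with probability at least $(3/4-\eta/3)^2>1/4$.
On success, the normalised state is within $2(\eta/3)/|a|\leq\eta$ of $(a/|a|)\ket{\nu_0}$.
By Lemma~\ref{lem:implement}, a trial takes time $\tO(B\sqrt\Delta)$.
Run $O(\log(1/\eta))$ trials, each on fresh memory, and keep the first success.
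\end{proof}

\subsection{Proof of the covariance inequalities}

\begin{proof}[Proof of Lemma~\ref{lem:defect}]
For each $D\subseteq E$, delete cycles from $D$ until a forest $F(D)$ remains.
Then $\partial F(D)=\partial D$.
Split this forest into edge-disjoint simple paths by repeatedly removing a path between two leaves of the same tree.
The ends of these paths are the vertices of $\partial D$, each occurring once.
Orient the paths, and denote the resulting family by $\Gamma(D)$.
All these choices are fixed as functions of $D$.

Let $I,J\sim\nu$ be independent and let $D:=I\oplus J$.
\emph{Switching} a path $\gamma\in\Gamma(D)$ means replacing $(I,J)$ by $(I\oplus\gamma,J\oplus\gamma)$.
Each edge of $\gamma$ belongs to exactly one of $I$ and $J$, and each end of $\gamma$ is a defect of exactly one of them.
Switching transfers each of these to the other subgraph.
It therefore preserves both $D$ and $\nu(I)\nu(J)$.

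Let $\chi_\gamma$ be $2$ if both ends of $\gamma$ lie in $\partial I$, let it be $-2$ if both lie in $\partial J$, and let it be $0$ otherwise.
Then
\[
  N(I)-N(J)=\sum_{\gamma\in\Gamma(D)}\chi_\gamma .
\]
Switching $\gamma$ negates $\chi_\gamma$ and leaves the other terms unchanged.
The law of the sum is thus unaffected by multiplying its terms by independent uniform signs.
Since $|\Gamma(D)|\leq n/2$, Jensen's inequality gives
\[
  \Ex_\nu\bigl[(N-\Ex_\nu N)^4\bigr]\leq\Ex\bigl[(N(I)-N(J))^4\bigr]
  \leq3\,\Ex\Bigl[\Bigl(\sum_\gamma\chi_\gamma^2\Bigr)^2\Bigr]\leq12n^2 .
\]
Switching also matches the terms having $\chi_\gamma=-2$ with those having $\chi_\gamma=2$, so
\begin{equation}\label{eqn:switch}
  \Cov_\nu(f,N)=\Ex\bigl[f(I)(N(I)-N(J))\bigr]
  =2\,\Ex\sum_{\gamma:\,\chi_\gamma=2}\bigl(f(I)-f(I\oplus\gamma)\bigr).
\end{equation}

For each path $\gamma$ in this sum, start from $I$ and flip the edges of $\gamma$ in order.
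An edge $e$ of $\gamma$, directed from $v$ to $u$, gives the move $(S,v,e)$ in which $S$ is $I$ with the part of $\gamma$ before $e$ flipped.
If $a$ is the first vertex of $\gamma$, then
\begin{equation}\label{eqn:defects}
  \partial S=\partial I\oplus\{a\}\oplus\{v\},\qquad
  \partial S'=\partial I\oplus\{a\}\oplus\{u\}.
\end{equation}
Let $\mathcal M=\mathcal M(I,J)$ be the set of all these moves.
They use distinct edges of $F(D)$, so $|\mathcal M|<n$.
For any move put $q(S,v,e):=\min\{p_S(v),p_{S'}(u)\}$.
Telescoping in \eqref{eqn:switch} and applying Cauchy--Schwarz gives
\begin{equation}\label{eqn:CS}
  \Cov_\nu(f,N)^2\leq4\,\Ex\Bigl[\sum_{\mathcal M}\frac1q\Bigr]\cdot
  \Ex\Bigl[\sum_{\mathcal M}q\,\bigl(f(S')-f(S)\bigr)^2\Bigr].
\end{equation}

\emph{The first factor.}
Recall that $a\in\partial I$.
If neither endpoint of $e$ lies in $\partial I$, then \eqref{eqn:defects} shows that $v\in\partial S$, $u\in\partial S'$ and $N(S)=N(S')=N(I)$.
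Such a move has $1/q\leq2N(I)$.
Every other move has $1/q\leq2n$, and its edge is incident to $\partial I$.
In a forest, $\sum_x\max\{\deg(x)-2,0\}$ is at most the number of leaves, and all leaves of $F(D)$ lie in $\partial D$.
The number of these other moves is therefore at most
\[
  \sum_{x\in\partial I}\deg_{F(D)}(x)\leq2N(I)+N(D)\leq3N(I)+N(J).
\]
Lemma~\ref{lem:ferro} gives $\Ex_\nu N\leq tn$, and hence
\begin{equation}\label{eqn:first}
  \Ex\Bigl[\sum_{\mathcal M}\frac1q\Bigr]\leq\Ex\bigl[2nN(I)+2n(3N(I)+N(J))\bigr]\leq10\,tn^2 .
\end{equation}

\emph{The second factor.}
Fix a move $(S,v,e)$.
Encode each pair $(I,J)$ with $(S,v,e)\in\mathcal M(I,J)$ by $U:=S\oplus I\oplus J$.
This encoding is injective.
Indeed, $U$ determines $D=S\oplus U$, and so determines the path $\gamma\in\Gamma(D)$ containing $e$.
Flipping the part of $\gamma$ before $e$ in $S$ and $U$ recovers $I$ and $J$.

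The flipped edges lie in $D$, so $\rho^I\rho^J=\rho^S\rho^U$.
Passing from $(S,U)$ to $(I,J)$ changes nothing if $v=a$.
Otherwise it changes the parities of $a$ and $v$ in both subgraphs.
The vertex $a$ is a defect of exactly one subgraph before and after.
The number of defects at $v$ decreases only if $v\in\partial S\cap\partial U$, and then it decreases by two.
As $t\leq1$, it follows that
\[
  \nu(I)\nu(J)\leq\nu(S)\nu(U)\bigl(1+t^{-2}\mathbf 1\{v\in\partial U\}\bigr).
\]
Summing over $U$ and using Lemma~\ref{lem:ferro} gives $\Pr((S,v,e)\in\mathcal M)\leq(1+1/t)\nu(S)$.
The same argument applies just after $e$ is flipped, with $S'$, $u$ and $U\oplus\{e\}$ in place of $S$, $v$ and $U$.
Consequently,
\[
  q(S,v,e)\Pr\bigl((S,v,e)\in\mathcal M\bigr)
  \leq\frac2t\,q(S,v,e)\min\{\nu(S),\nu(S')\}\leq\frac{2\Delta}t\,c(S,v,e).
\]
By \eqref{eqn:Dirichlet}, the second expectation in \eqref{eqn:CS} is at most $(4\Delta/t)\,\cE_\nu(f,f)$.
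Combining this with \eqref{eqn:first} cancels $t$ and proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:edge}]
Under $\nu$, the edges are independent with probabilities $x_e:=s\rho_e/(1+s\rho_e)\leq1/2$, and $\sum_ex_e\leq B$.
The fourth central moment of $|S|$ is thus at most $B+3B^2\leq4B^2$.
Write $\nabla_ef(S):=f(S\cup\{e\})-f(S\setminus\{e\})$.
By independence and Cauchy--Schwarz,
\[
  \Cov_\nu(f(S),|S|)^2=\Bigl(\sum_ex_e(1-x_e)\Ex_\nu\nabla_ef\Bigr)^2
  \leq B\sum_e\sum_{S\ni e}\nu(S)\bigl(\nabla_ef(S)\bigr)^2 .
\]
If $e\in S$, then $\nu(S)\leq\nu(S\setminus\{e\})$.
Each of the four moves between $S$ and $S\setminus\{e\}$ therefore has $c\geq\nu(S)/(2n\Delta)$.
By \eqref{eqn:Dirichlet}, the double sum is at most $n\Delta\,\cE_\nu(f,f)$.
\end{proof}

\subsection{Proof of the Poincar\'e inequality for two defects}

For even subgraphs, we combine the cycle routing of \cite{FGZ26} with the Poincar\'e inequality on a hypercube.
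Subgraphs with two defects are then reduced to even ones by switching one path, as is done for matchings in \cite{CVY26}.

\begin{proof}[Proof of Lemma~\ref{lem:worm}]
Let $Z:=Z_\emptyset+t_*^2\sum_{|Y|=2}Z_Y$ be the normalising constant of $\pi_*$, and define
\[
  \mathcal D:=\sum_{\substack{S\in\Omega_{\leq2},\ e\notin S\\S\cup\{e\}\in\Omega_{\leq2}}}
  \rho^{S\cup\{e\}}\bigl(f(S\cup\{e\})-f(S)\bigr)^2 .
\]
If $S$ and $S'=S\oplus\{e\}$ both lie in $\Omega_{\leq2}$, we can name the endpoints of $e$ so that $v\in\partial S$ unless $S$ is even, and $u\in\partial S'$ unless $S'$ is even.
Each defect is selected with probability at least $1/4$.
In an even state, each vertex is selected with probability $1/n\geq t_*^2/4$.
Hence this move and its reverse have $c\geq t_*^2\rho^{S\cup\{e\}}/(4\Delta Z)$, which gives
\begin{equation}\label{eqn:worm:form}
  \mathcal D\leq36\,n^2\Delta Z\,\cE_{\pi_*}(f,f).
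\end{equation}
We will also use that, for fixed $S$, $e$ and $Y$,
\begin{equation}\label{eqn:encoding}
  \sum_{U\in\Omega_Y:\ e\in S\oplus U}\rho^S\rho^U\leq\rho^{S\cup\{e\}}Z_\emptyset .
\end{equation}
Each term on the left equals $\rho^{S\cup\{e\}}\rho^{U\setminus\{e\}}$.
The sets $U\setminus\{e\}$ are distinct and all have the same defects, so \eqref{eqn:encoding} follows from Lemma~\ref{lem:ferro}.

\emph{Even subgraphs.}
Fix a decomposition of each even subgraph $D$ into edge-disjoint oriented simple cycles, allowing cycles of length two.
Let $I,J\sim\nu_0$ be independent and let $D:=I\oplus J$.
Switching cycles of $D$ preserves $\nu_0(I)\nu_0(J)$.
Conditional on its orbit under these switches, $(I,J)$ is therefore uniform on a hypercube.
Switching all cycles exchanges $I$ and $J$, so $f(I)$ and $f(J)$ have the same conditional law.
The Poincar\'e inequality on the hypercube gives
\[
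  \Var_{\nu_0}f=\frac12\Ex\bigl[(f(I)-f(J))^2\bigr]
  \leq2\,\Ex\Var(f(I)\mid\text{orbit})
  \leq\frac12\,\Ex\sum_{Q}\bigl(f(I)-f(I\oplus Q)\bigr)^2,
\]
where $Q$ ranges over the cycles of $D$.

Flip the edges of $Q$ in cyclic order, starting from an edge $e_0$.
All intermediate subgraphs lie in $\Omega_{\leq2}$.
Apply Cauchy--Schwarz, and then average over the $|Q|$ choices of $e_0$.
This bounds $(f(I)-f(I\oplus Q))^2$ by the sum of $(f(S\oplus\{e\})-f(S))^2$ over all $e_0$ and all flips $(S,e)$ made from that start.

The triple $(S,e,U)$ with $U:=S\oplus D$ determines $(I,J,e_0)$.
It gives $D$, and hence $Q$.
If $S$ is even, then $e_0=e$.
Otherwise the tail of $e_0$ is the defect of $S$ other than the tail of $e$.
Undoing the flips recovers $I$ and $J$.
Also $\partial U=\partial S$, $e\in S\oplus U$ and $\rho^I\rho^J=\rho^S\rho^U$.
Each term of $\mathcal D$ corresponds to two pairs $(S,e)$, so \eqref{eqn:encoding} yields
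\begin{equation}\label{eqn:even:variance}
  Z_\emptyset\Var_{\nu_0}f\leq\mathcal D .
\end{equation}

\emph{Subgraphs with two defects.}
Let $\bar f:=\Ex_{\nu_0}f$.
For $(I,J)\in\Omega_2\times\Omega_\emptyset$, the set $D:=I\oplus J$ contains a simple path $\gamma$ between its two defects.
Fix and orient $\gamma$ as a function of $D$.
Switching $\gamma$ is a bijection from $\Omega_2\times\Omega_\emptyset$ to $\Omega_\emptyset\times\Omega_2$ that preserves $\rho^I\rho^J$.
By Lemma~\ref{lem:ferro} and \eqref{eqn:even:variance},
\[
  \sum_{I,J}\rho^I\rho^J\bigl(f(I\oplus\gamma)-\bar f\bigr)^2
  =\Bigl(\sum_{|Y|=2}Z_Y\Bigr)Z_\emptyset\Var_{\nu_0}f\leq\frac{n^2}2Z_\emptyset\mathcal D .
\]
Next flip the fewer than $n$ edges of $\gamma$ in order.
For a flip $(S,e)$, the set $U:=S\oplus D$ again determines $(I,J)$.
The last vertex of $\gamma$ is one of the two defects of $S$.
Given $S$, there are thus at most $2n$ possibilities for $\partial D$, and hence for $\partial U$.
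Cauchy--Schwarz and \eqref{eqn:encoding} give
\[
  \sum_{I,J}\rho^I\rho^J\bigl(f(I)-f(I\oplus\gamma)\bigr)^2\leq n\cdot2n\cdot2Z_\emptyset\mathcal D .
\]
Using $(x+y)^2\leq2x^2+2y^2$ and dividing by $\sum_J\rho^J=Z_\emptyset$, we obtain
\[
  \sum_{I\in\Omega_2}\rho^I\bigl(f(I)-\bar f\bigr)^2\leq9n^2\mathcal D .
\]
Together with \eqref{eqn:even:variance}, this shows that $Z\Var_{\pi_*}f\leq\mathcal D+9n^2t_*^2\mathcal D=2\mathcal D$.
The lemma now follows from \eqref{eqn:worm:form}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

It remains to balance the degrees of the contracted graph and to recover the spins.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta:=\eps/6$, and compute $\cP$ by Theorem~\ref{thm:sparse}.
Let $G'$ be obtained from $G$ by adding the ghost vertex, contracting the blocks of $\cP$, and discarding loops.
It has at most $n+1$ vertices and, if the sparsification succeeded, total weight at most $B_0+n$.
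A sample from the zero-field model on $G'$ gives a sample from $\mu_\cP$ in time $\tO(n)$.

In general we represent $G'$ implicitly.
The array of a block is the concatenation of the arrays of its members, including their ghost edges, with the ports of internal edges made blank.
There are $M=2(m+n)$ ports.
Tables of blocks and offsets can be built in time $\tO(n)$, after which a query to $G'$ takes time $\tO(1)$.
If $G$ is simple and all $\beta_e\geq\beta$, we instead build $G'$ explicitly from the list $E_\cP$.
It then has $M=\tO_\beta(n)$ ports.

Let $d:=\lceil M/n\rceil$.
Cut the array of each vertex of $G'$ into consecutive pieces of $d$ ports, where the last piece may be shorter.
Make each piece a vertex, and join consecutive pieces of the same array by a new edge of weight $1$.
This adds at most $M/d\leq n$ vertices and the same number of edges.
The resulting graph $H$ has at most $2n+1$ vertices and at most $\Delta:=d+2$ ports per vertex.
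Its total weight is at most $B:=B_0+2n+1$, and it can be queried in time $\tO(1)$.
Edges of weight $1$ force equal spins, so the zero-field models on $H$ and $G'$ are equivalent.

Apply Theorem~\ref{thm:even} to $H$.
This gives an edge array whose state is close to $\ket{\nu_0}$.
As explained in Section~\ref{sec:sparse}, we can use this array as a random set $S$ without measuring it, and we can look up an independent $\rho$-percolation $X$ on $H$.
Find the components of $S\cup X$ by Lemma~\ref{lem:forest}, and give them independent uniform spins.
Flip all spins if the ghost has spin $0$.
Finally, give each vertex of $G$ the spin of its block.
If any subroutine reports failure, output an arbitrary configuration.

With exact subroutines, the output has law $\mu_\cP$ by Proposition~\ref{prop:coupling}.
There are five errors of at most $\eta$ each: failure of the sparsification, the distance from $\mu_\cP$ to $\mu$, failure of the state preparation, the distance of the prepared state from $\ket{\nu_0}$, and failure of the last forest computation.
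We have so far treated rotations as exact.
There are $\tO(m+n)$ of them, so computing their angles to $O(\log((m+n)/\eps))$ bits adds at most $\eta$ more.
The total error is at most $\eps$.

The time spent after sparsification is
\[
  \tO\bigl(B\sqrt\Delta+\sqrt{Mn}+n\bigr).
\]
In general $B=\tO(n)$ and $\Delta=O(1+m/n)$, so this is $\tO(\sqrt{mn}+n)$.
In the simple case $B$ and $M$ are $\tO_\beta(n)$ and $\Delta=\tO_\beta(1)$, so it is $\tO_\beta(n)$.
The sparsification obeys the same bounds.
\end{proof}

\section{Concluding remarks}

Theorems~\ref{thm:main} and~\ref{thm:lower} determine the quantum complexity of the problem up to polylogarithmic factors.
They do not give a faster classical sampler.
Our classical lower bound reflects only the cost of reading a dense graph, and it remains open whether classical time $\tO(m+n)$ is possible on all graphs.
On sparse graphs, the quantum speed-up comes from Lemmas~\ref{lem:filter} and~\ref{lem:anneal}, which pay the square root of a constant of order $n^2\Delta$.

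The algorithm also relies on random access gates, since each walk step addresses an edge in superposition.
Simulating these gates directly by one- and two-qubit gates costs a factor proportional to the size of the memory.
We do not know whether ordinary quantum circuits of near-linear size can sample from every ferromagnetic Ising model.

\begin{thebibliography}{HJLWZ26}

\bibitem[AdW22]{AdW22}
S.~Apers and R.~de~Wolf, \emph{Quantum speedup for graph sparsification, cut approximation, and Laplacian solving}, SIAM J. Comput. \textbf{51} (2022).

\bibitem[AGJL25]{AGJL25}
S.~Apers, M.~Gao, Z.~Ji, and C.~Liu, \emph{Quantum speedup for sampling random spanning trees}, arXiv:2504.15603, 2025.

\bibitem[Amb07]{Amb07}
A.~Ambainis, \emph{Quantum walk algorithm for element distinctness}, SIAM J. Comput. \textbf{37} (2007), 210--239.

\bibitem[ARZ26]{ARZ26}
S.~Apers, J.~Roland, and Y.~Zhang, \emph{Elfs, transducers and quantum walks}, arXiv:2605.30013, 2026.

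\bibitem[BBHT98]{BBHT98}
M.~Boyer, G.~Brassard, P.~H{\o}yer, and A.~Tapp, \emph{Tight bounds on quantum searching}, Fortschr. Phys. \textbf{46} (1998), 493--505.

\bibitem[BJY24]{BJY24}
A.~Belovs, S.~Jeffery, and D.~Yolcu, \emph{Taming quantum time complexity}, Quantum \textbf{8} (2024); arXiv:2311.15873.

\bibitem[BK15]{BK15}
A.~A. Bencz\'ur and D.~R. Karger, \emph{Randomized approximation schemes for cuts and flows in capacitated graphs}, SIAM J. Comput. \textbf{44} (2015), 290--319.

\bibitem[CAG26]{CAG26}
A.~Cornelissen, S.~Apers, and S.~Gribling, \emph{Improved quantum volume estimation with transducers and amortized quantum walks}, arXiv:2609.40217, 2026.

\bibitem[CGHT16]{CGHT16}
A.~Collevecchio, T.~M. Garoni, T.~Hyndman, and D.~Tokarev, \emph{The worm process for the Ising model is rapidly mixing}, J. Stat. Phys. \textbf{164} (2016), 1082--1102.

\bibitem[CVY26]{CVY26}
X.~Chen, E.~Vigoda, and X.~Yang, \emph{Faster FPRAS for the permanent via restricted Poincar\'e inequalities and coupled flows}, arXiv:2608.26599, 2026.

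\bibitem[CZ23]{CZ23}
X.~Chen and X.~Zhang, \emph{A near-linear time sampler for the Ising model with external field}, SODA, 2023.

\bibitem[DHHM06]{DHHM06}
C.~D\"urr, M.~Heiligman, P.~H{\o}yer, and M.~Mhalla, \emph{Quantum query complexity of some graph problems}, SIAM J. Comput. \textbf{35} (2006), 1310--1328.

\bibitem[ES88]{ES88}
R.~G. Edwards and A.~D. Sokal, \emph{Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm}, Phys. Rev. D \textbf{38} (1988), 2009--2012.

\bibitem[FGZ26]{FGZ26}
W.~Feng, H.~Guo, and Y.~Zhang, \emph{An $\widetilde O(n^2)$-time sampler for zero-field ferromagnetic Ising models}, arXiv:2609.26197, 2026.

\bibitem[GJ09]{GJ09}
G.~Grimmett and S.~Janson, \emph{Random even graphs}, Electron. J. Combin. \textbf{16} (2009), R46.

\bibitem[GJ18]{GJ18}
H.~Guo and M.~Jerrum, \emph{Random cluster dynamics for the Ising model is rapidly mixing}, Ann. Appl. Probab. \textbf{28} (2018), 1292--1313.

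\bibitem[HJLWZ26]{HJLWZ26}
Y.~He, T.~Jiang, Z.~Lei, S.~Wang, and C.~Zhang, \emph{Understanding simulated annealing: from weak Poincar\'e inequalities to a discrete optimal transport framework}, arXiv:2605.05877, 2026.

\bibitem[JS93]{JS93}
M.~Jerrum and A.~Sinclair, \emph{Polynomial-time approximation algorithms for the Ising model}, SIAM J. Comput. \textbf{22} (1993), 1087--1116.

\bibitem[Kar99]{Kar99}
D.~R. Karger, \emph{Random sampling in cut, flow, and network design problems}, Math. Oper. Res. \textbf{24} (1999), 383--413.

\bibitem[K\v SW07]{KSW07}
H.~Klauck, R.~\v Spalek, and R.~de~Wolf, \emph{Quantum and classical strong direct product theorems and optimal time-space tradeoffs}, SIAM J. Comput. \textbf{36} (2007), 1472--1493.

\bibitem[Mia26]{Mia26}
T.~Miao, \emph{Near-linear-time sampling of the ferromagnetic Ising model at the tree uniqueness threshold}, arXiv:2611.04786, 2026.

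\bibitem[NI92]{NI92}
H.~Nagamochi and T.~Ibaraki, \emph{A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph}, Algorithmica \textbf{7} (1992), 583--596.

\bibitem[PS01]{PS01}
N.~Prokof'ev and B.~Svistunov, \emph{Worm algorithms for classical statistical models}, Phys. Rev. Lett. \textbf{87} (2001), 160601.

\bibitem[RW99]{RW99}
D.~Randall and D.~Wilson, \emph{Sampling spin configurations of an Ising system}, SODA, 1999.

\bibitem[SBBK08]{SBBK08}
R.~D. Somma, S.~Boixo, H.~Barnum, and E.~Knill, \emph{Quantum simulations of classical annealing processes}, Phys. Rev. Lett. \textbf{101} (2008), 130504.

\bibitem[Sze04]{Sze04}
M.~Szegedy, \emph{Quantum speed-up of Markov chain based algorithms}, FOCS, 2004.

\bibitem[WA08]{WA08}
P.~Wocjan and A.~Abeyesinghe, \emph{Speedup via quantum sampling}, Phys. Rev. A \textbf{78} (2008), 042336.

\end{thebibliography}

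\appendix

\section{Lower bounds}\label{sec:lower}

As in \cite{DHHM06,AGJL25}, the quantum lower bound hides many search problems in the edge weights.
A sample solves these problems only approximately, so we use the strong direct product theorem of Klauck, \v Spalek and de~Wolf.

\begin{proposition}[\cite{KSW07}]\label{prop:product}
There are constants $c_1,c_2>0$ such that the following holds.
Any quantum algorithm that makes at most $c_1k\sqrt d$ queries to a matrix $z\in\{0,1\}^{k\times d}$ has worst-case success probability at most $2^{-c_2k}$ for computing the ORs of all $k$ rows.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(1) Take the complete bipartite graph with $k$ row vertices and $d$ column vertices, and add a path through the column vertices.
Then $n=k+d\leq2k$ and $kd\leq m\leq2kd$.
Give interaction $n^3$ to the path edges and to each edge $(i,j)$ with $z_{ij}=1$.
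Give interaction $1$ to all other edges.
A query to this instance costs at most two queries to $z$.

By \eqref{eqn:domination}, with probability $1-O(1/n)$ all column vertices and all vertices of nonzero rows have the same spin.
The spins of zero rows are uniform and independent of everything else.
Choose a constant $r\geq2$ such that the binary entropy of $2^{1-r}$ is at most $c_2/2$.
Given $r$ independent samples, guess that a row is nonzero if its spin agrees with that of the first column in all $r$ samples.
For exact samples, Hoeffding's inequality shows that at most $2^{1-r}k$ guesses are wrong with probability $1-o(1)$, uniformly in $d$ and $z$ as $k\to\infty$.

Suppose a sampler has error $1/2$ and makes $T$ queries.
Then $r$ independent runs can be coupled to equal $r$ exact samples with probability at least $2^{-r}$.
After forming the guesses, flip those in a set chosen uniformly among all sets of at most $2^{1-r}k$ rows.
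There are at most $2^{c_2k/2}$ such sets.
All $k$ answers are now correct with probability at least $(2^{-r}-o(1))2^{-c_2k/2}$, which exceeds $2^{-c_2k}$ for large $k$.
Proposition~\ref{prop:product} gives $2rT>c_1k\sqrt d\geq c_1\sqrt{mn}/2$.

(2) Let $\rho:=(\beta-1)/(\beta+1)$ and $\eps:=\rho^5/8$, and assume that $k:=\lfloor n/3\rfloor\geq3$.
Let $G_0$ consist of two disjoint $k$-cliques and a path through all remaining vertices, from a vertex $x$ of the first clique to a vertex $y$ of the second.
Choose a uniformly random edge $uu'$ in the first clique and a uniformly random edge $ww'$ in the second.
Form $G_1$ by replacing these edges with $uw$ and $u'w'$, using the same four ports.
Both graphs are simple and connected, and they have the same degrees.

By Proposition~\ref{prop:coupling}, $\mu(\sigma_x=\sigma_y)=(1+p)/2$, where $p$ is the probability that $S\cup X$ connects $x$ and $y$.
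In $G_0$ the path edges are bridges and lie in no even subgraph, so $p\leq\rho^k$.
In $G_1$ there is a path of length at most five from $x$ to $y$, so $p\geq\rho^5$.

Run a classical sampler that makes at most $T$ queries on $G_0$ and on $G_1$, with the same random bits.
The two runs agree unless the run on $G_0$ queries a port of one of the two chosen edges.
This has probability at most $T/\binom k2$.
Therefore
\[
  \frac{\rho^5-\rho^k}2\leq2\eps+\frac{T}{\binom k2},
\]
and $T=\Omega_\beta(n^2)$.
\end{proof}

\end{document}
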